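\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Att}{\mathcal{A}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\ub}{\bar u}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\allowdisplaybreaks

\title{On the rate at which Navier--Stokes flows approach a steady state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the incompressible Navier--Stokes equations with an arbitrary time-independent force, in a bounded domain or on a torus of dimension two or three. We prove that a solution cannot converge to a steady state $\ub$ faster than exponentially unless it eventually equals $\ub$, and that exponential convergence always takes place along normal modes of $\ub$. Foias and Saut proved this in 1984 for potential forces, for which $\ub=0$. We obtain it for steady states of any size, by showing that the Dirichlet ratio of $u(t)-\ub$ is bounded uniformly in time. Our bounds for this ratio and for the decay rate are polynomial in the size of the flow.
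\end{abstract}

\section{Introduction}

Let $(u(t):t\ge0)$ be a trajectory of an autonomous parabolic equation
\begin{equation}\label{eq:general}
\frac{du}{dt}+Au=F(u)
\end{equation}
in a space of square integrable functions on a bounded domain $\Omega$. Here $A$ is a positive self-adjoint elliptic operator and $F$ is of lower order. If $\ub$ is an equilibrium, linear stability theory gives upper bounds for the distance from $u(t)$ to $\ub$. This article is about lower bounds. The basic question is one of unique continuation at $t=\infty$: can one have
\begin{equation}\label{eq:super}
\|u(t)-\ub\|_{L^2}=O(e^{-at})\quad\text{as }t\to\infty,\qquad\text{for every }a>0,
\end{equation}
although $u(t)\neq\ub$? Such a trajectory would settle down without exciting any normal mode of $\ub$, and the linearised equation would say nothing about its asymptotics.

\smallskip

For the Navier--Stokes equations with a potential force the only equilibrium is $\ub=0$, and Foias and Saut \cite{FS84} showed that \eqref{eq:super} is impossible. They proved that the \emph{Dirichlet ratio}
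\begin{equation}\label{eq:ratio}
\phi(t)=\frac{\|\nabla(u(t)-\ub)\|^2_{L^2}}{\|u(t)-\ub\|^2_{L^2}}
\end{equation}
converges to an eigenvalue of the Stokes operator, and that this eigenvalue is the exact decay rate. The method extends to other equations whose linearisation at the limit is self-adjoint, see \cite{G86}. For a general force, however, the equation for $u-\ub$ contains the transport term $\ub\cdot\nabla$, which is neither self-adjoint nor decaying in time. The classical convexity arguments \cite{AN67,BT73} then give only $\phi'\le C\phi$, and hence a doubly exponential lower bound $\exp(-Ce^{Ct})$. On the two-dimensional attractor they bound $\phi$ by a multiple of the logarithm of the inverse distance \cite{K07}, which again allows doubly exponential decay.

Uniform bounds for Dirichlet ratios are known when the spectrum of $A$ has large gaps, through the theory of inertial manifolds \cite{Z14}. This covers reaction-diffusion equations on the square two-torus (see \cite{KN26}) and, by a recent result \cite{IKX26}, the Navier--Stokes equations on the sphere. It does not cover Navier--Stokes flows on flat tori or in general bounded domains. There are also smooth autonomous parabolic equations in which two distinct trajectories do merge superexponentially \cite{EKZ13,KZ18}. These examples are built on periodic motions, so a general argument has to use that $\ub$ is stationary. For the \emph{linearised} equation, \eqref{eq:super} is excluded by Keldysh's completeness theorem \cite{K71}, see also \cite{Y89}. But completeness does not control the spectral projections, and an exponential dichotomy at a high level of the spectrum survives the non-linearity only in a neighbourhood of $\ub$ that shrinks with the level. As far as we know, the question has remained open for the Navier--Stokes equations with a general force, even on the two-dimensional torus. We answer it here.

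\smallskip

Let $d\in\{2,3\}$, and let $\Omega$ be a smooth bounded domain in $\R^d$ or a flat $d$-dimensional torus. After rescaling we may take the viscosity equal to one, so the equations are
\begin{equation}\label{eq:NS}
\frac{\partial u}{\partial t}-\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \nabla\cdot u=0\qquad\text{in }(0,\infty)\times\Omega .
\end{equation}
We impose $u=0$ on $\partial\Omega$ in the first case and $\int_\Omega u=0$ in the second. Let $H$ be the usual subspace of solenoidal fields in $L^2$, let $\mathbb P$ be the orthogonal projection onto $H$, and let $A=-\mathbb P\Delta$ be the Stokes operator. The force $f\in H$ does not depend on time. The linearisation at a steady state $\ub$ is
\begin{equation}\label{eq:L}
Lv=Av+\mathbb P\big[(\ub\cdot\nabla)v+(v\cdot\nabla)\ub\big].
\end{equation}
It has compact resolvent and finitely many eigenvalues in each left half-plane. The notions of Leray--Hopf and strong solution are recalled in Section~\ref{sec:NS}. Our main result describes all the rates at which a steady state can be approached.

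\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $f\in H$, and let $\ub$ be any steady state of \eqref{eq:NS}. Let $u$ be a Leray--Hopf solution with $u(t)\to\ub$ in $L^2$ as $t\to\infty$. Then either $u(t)=\ub$ for all large $t$ (for all $t\ge0$ if $d=2$), or the limit
$$
\mu=-\lim_{t\to\infty}\frac1t\log\|u(t)-\ub\|_{L^2}
$$
exists, is finite, and is the real part of an eigenvalue of $L$. If in the second case $\mu>0$, then
$$
\|u(t)-\ub-e^{-tL}\xi\|_{L^2}=O(e^{-at})\qquad\text{as }t\to\infty,
$$
for some $a>\mu$ and some $\xi\ne0$ in the sum of the generalised eigenspaces of $L$ whose eigenvalues have real part $\mu$.
\end{theorem}

No smallness, stability or genericity is assumed. The case $\mu=0$ can occur only if $L$ has an eigenvalue on the imaginary axis. The substance of the theorem is that $\mu$ is finite. This follows from the next estimate, which does not require $u$ to converge and whose constants do not depend on the length of the time interval.

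\begin{theorem}\label{thm:quant}
There is a constant $C=C(\Omega)$ with the following property. Let $\ub$ be a steady state of \eqref{eq:NS}, and let $u$ be a strong solution on $[0,T]$ with $u(0)\neq\ub$. Suppose that, for some $R\ge2$,
\begin{equation}\label{eq:R}
\sup_{0\le t\le T}\|u(t)\|_{L^\infty}+\|\ub\|_{L^\infty}+\|\nabla\ub\|_{L^3}\le R .
\end{equation}
Put $K=\max\{\phi(0),\,CR^2\log^2R\}$, with $\phi$ as in \eqref{eq:ratio}. Then for all $t\in[0,T]$,
\begin{align}
\|u(0)-\ub\|_{L^2}&\le\exp\big((K+CR\sqrt K\log K)\,t\big)\,\|u(t)-\ub\|_{L^2},\label{eq:lowerNS}\\[1mm]
\phi(t)&\le C\big(K+R^3K^{(d-1)/2}\big).\label{eq:ratioNS}
\end{align}
\end{theorem}

In two dimensions \eqref{eq:ratioNS} gives $\sup_t\phi(t)\le C(\phi(0)+R^6)$. In Corollary~\ref{cor:attractor} we deduce a reverse Poincar\'e inequality between any point of the global attractor and any steady state.

The proof uses the Laplace transform of $u-\ub$ on a time interval during which $\phi\ge K$. At real part of order $K$, the resolvent of $L$ can be large only in a horizontal strip of width about $R\sqrt K$. On the other hand the non-linear term decays faster than $u-\ub$ does, so its transform stays under control for a further distance of order $K$ along this strip. The maximum principle in a long thin rectangle then makes the size of the resolvent inside the strip almost irrelevant. The use of Laplace transforms and Phragm\'en--Lindel\"of arguments for such questions goes back to Keldysh \cite{K71} and to Agmon and Nirenberg \cite{AN63}. What we add is a version that is local both in time and in the spectral variable, with the Dirichlet ratio selecting the time interval and the piece of the spectrum.

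\begin{remark}[Discussion of Condition \eqref{eq:R} and of the bounds]\label{rem:discussion}
When $d=2$, every solution satisfies \eqref{eq:R} on $[t_0,\infty)$ for each $t_0>0$, with some finite $R$. When $d=3$, a Leray--Hopf solution that converges in $L^2$ satisfies it from some time on. See Proposition~\ref{prop:NS} and Lemma~\ref{lem:eventual}.

\smallskip

The leading term $K$ in the exponent of \eqref{eq:lowerNS} cannot be improved for large $\phi(0)$: on the torus with $f=0$, a single Fourier mode decays exactly at the rate $\phi(0)$. The threshold $R^2\log^2R$ is optimal up to the logarithm in the abstract setting of Proposition~\ref{prop:abstract}, where $b$ plays the role of $R$. Indeed, the Dirichlet eigenvalues of $-\partial_x^2+b\,\partial_x$ on $(0,\pi)$ are $j^2+b^2/4$, so the solution starting from $\sin x$ has $\phi(0)=1$ and asymptotic decay rate at least $b^2/4$. We do not claim that the powers of $R$ are optimal for \eqref{eq:NS} itself.

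\smallskip

One of the two solutions being compared must be stationary. We prove nothing about the difference of two arbitrary trajectories, nor about the existence of inertial manifolds.
\end{remark}

\section{Proofs of main results}

Theorem~\ref{thm:quant} is a special case of Proposition~\ref{prop:abstract} below. Theorem~\ref{thm:main} then follows by a standard dichotomy argument, given at the end of the section.

\medskip

We work in a real Hilbert space $H$ with norm $|\cdot|$, complexified when needed. Let $A$ be a positive self-adjoint operator with compact inverse, and write
$$
\|v\|=|A^{1/2}v|,\qquad\|v\|_*=|A^{-1/2}v|,\qquad\text{so that}\qquad|v|^2\le\|v\|\,\|v\|_* .
$$
Let $B:D(A^{1/2})\to H$ be linear and put $L=A+B$. We assume that, for some $c_0>0$, $d\ge1$ and $b\ge2$,
\begin{equation}\label{eq:H1}
\#\{\text{eigenvalues of $A$ in }(0,\lambda]\}\le c_0\lambda^{d/2}\quad\text{for all }\lambda>0,\qquad |Bv|\le b\|v\| .
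\end{equation}
Eigenvalues are counted with multiplicity. The first condition implies $\|v\|_*\le c_0^{1/d}|v|$. We consider a function $w\in L^2(0,T;D(A))\cap H^1(0,T;H)$ such that, for some $\alpha\in(0,1]$ and $\beta\ge0$ and almost every $t$,
\begin{equation}\label{eq:H2}
w'+Lw=h,\qquad|h|\le b\|w\|,\qquad\|h\|_*\le\beta|w|^\alpha\|w\|,\qquad\beta|w|^\alpha\le b .
\end{equation}
Its Dirichlet ratio is $\phi=\|w\|^2/|w|^2$.

\begin{proposition}\label{prop:abstract}
There are constants $C_0$ and $C$, depending only on $c_0,d,\alpha$, with the following property. Assume \eqref{eq:H1}, \eqref{eq:H2} and $w(0)\neq0$. Let
$$
K\ge\max\{\phi(0),\,C_0b^2\log^2b\},\qquad\delta=2d\,b\sqrt K\log K .
$$
Then $5\delta\le K/4$, and for all $t\in[0,T]$,
\begin{align}
|w(t)|&\ge e^{-(K+5\delta)t}|w(0)|,\label{eq:lower}\\[1mm]
\phi(t)&\le C\big(K+b^3K^{(d-1)/2}\big).\label{eq:upper}
\end{align}
\end{proposition}

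The first step of the proof is the classical differential inequality for the Dirichlet ratio \cite{BT73}, in the form used in \cite[Proposition~2.1]{KN26}. We need it only over very short times. The later steps use two resolvent bounds, Lemmas~\ref{lem:outside} and~\ref{lem:line}, which are proved in Section~\ref{sec:resolvent}.

\begin{proof}[Proof of Proposition~\ref{prop:abstract}]
The letter $C$ denotes constants that depend only on $c_0,d,\alpha$, and not on $C_0$. The function $\sqrt K/\log K$ increases for $K\ge e^2$, and at $K=C_0b^2\log^2b$ it is at least $b\sqrt{C_0}/(2\log C_0+4)$. By taking $C_0$ large we may therefore assume that $K$ exceeds any given constant and that
\begin{equation}\label{eq:sizes}
80\ell\le\delta\le\frac{\alpha K}{20},\qquad\text{where }\ \ell=4b\sqrt K .
\end{equation}
In particular $\sqrt K\ge16b$ and $5\delta\le K/4$.

\medskip
\emph{Step 1: the Dirichlet ratio, and a reduction.}
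Write $w'+Aw=k$, where $k=h-Bw$ satisfies $|k|\le2b\|w\|$. As long as $w\ne0$, the function $\phi$ is absolutely continuous. Since $Aw-\phi w$ is orthogonal to $w$,
$$
\phi'=\frac{2\langle w',Aw-\phi w\rangle}{|w|^2}
=\frac{2\big(\langle k,Aw-\phi w\rangle-|Aw-\phi w|^2\big)}{|w|^2}\le\frac{|k|^2}{2|w|^2}.
$$
Together with the energy identity this gives
\begin{equation}\label{eq:ode}
\phi'\le2b^2\phi,\qquad\big|(\log|w|)'+\phi\big|\le2b\sqrt\phi .
\end{equation}
So $\phi$ and $\log|w|$ stay bounded up to any finite time, and $w$ does not vanish on $[0,T]$.

On the set where $\phi\le K$, the bound \eqref{eq:upper} is trivial and $(\log|w|)'\ge-(K+\delta)$ almost everywhere. The set where $\phi>K$ is a countable union of intervals, and $\phi=K$ at the left end of each of them. Since $\log|w|$ is absolutely continuous, it is enough to prove \eqref{eq:lower} and \eqref{eq:upper} on each such interval, with its left end as the origin of time. We may thus assume that
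\begin{equation}\label{eq:reduction}
\phi(0)=K\le\phi(t)\qquad\text{for all }t\in[0,T].
\end{equation}
This assumption is preserved when $T$ is decreased, so we only need to treat $t=T$. Put $r=|w(0)|$.

\medskip
\emph{Step 2: the Laplace transform.}
Define the entire functions $\hat w(z)=\int_0^Te^{zt}w(t)\,dt$ and $\hat h(z)=\int_0^Te^{zt}h(t)\,dt$. Then $\hat w(z)\in D(A)$, and integration by parts gives
\begin{equation}\label{eq:laplace}
(L-z)\hat w(z)=g(z),\qquad g(z)=w(0)-e^{zT}w(T)+\hat h(z).
\end{equation}
We show that $\hat h$ is controlled well beyond $\re z=K$. Put $\kappa=K-\delta$. By \eqref{eq:ode} and \eqref{eq:reduction},
\begin{equation}\label{eq:energy}
\frac12\frac{d}{dt}|w|^2\le-\Big(1-\frac{2b}{\sqrt K}\Big)\|w\|^2 .
\end{equation}
Using $|w|^2\le\|w\|^2/K$ and $\delta\ge4b\sqrt K$, we obtain
$$
\frac{d}{dt}\big(e^{2\kappa t}|w|^2\big)\le-\frac{2(\delta-2b\sqrt K)}{K}\,e^{2\kappa t}\|w\|^2\le-\frac\delta K\,e^{2\kappa t}\|w\|^2 .
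$$
Hence $|w(t)|\le re^{-\kappa t}$ and $\int_0^Te^{2\kappa t}\|w\|^2dt\le Kr^2/\delta$. Let $x=\re z\le(1+\alpha/2)K$. Then $(1+\alpha)\kappa-x\ge\alpha K/2-2\delta\ge\alpha K/4$. By \eqref{eq:H2} and the Cauchy--Schwarz inequality,
$$
\|\hat h(z)\|_*\le\beta r^\alpha\int_0^Te^{-\alpha Kt/4}\,e^{\kappa t}\|w\|\,dt\le b\Big(\frac{2}{\alpha K}\Big)^{1/2}\Big(\frac{Kr^2}{\delta}\Big)^{1/2}\le Cbr .
$$
Consequently
\begin{equation}\label{eq:g}
\|g(z)\|_*\le Cb\big(r+e^{xT}|w(T)|\big)\qquad\text{whenever }x=\re z\le(1+\alpha/2)K .
\end{equation}

\medskip
\emph{Step 3: from a vertical line back to the time variable.}
Let $x\in[K,2K]$, and suppose that $|\hat w(z)|\le\Gamma$ and $\|g(z)\|_*\le\Gamma$ on the whole line $\re z=x$. We claim that
\begin{equation}\label{eq:plancherel}
\int_0^Te^{2xt}\,\frac{|w(t)|^2}{\phi(t)}\,dt\le Cb^2\Gamma^2 .
\end{equation}
Pair \eqref{eq:laplace} with $\hat w$ and take real parts. This gives $\|\hat w\|^2\le2K\Gamma^2+(1+b)\Gamma\|\hat w\|$, so $\|\hat w\|\le C\sqrt K\,\Gamma$ on the line. Since $z\hat w=A\hat w+B\hat w-g$, it follows that $\|\hat w(z)\|_*\le Cb\sqrt K\,\Gamma/|z|$. By Plancherel's theorem,
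$$
\int_0^Te^{2xt}\|w\|_*^2\,dt=\frac1{2\pi}\int_\R\|\hat w(x+i\tau)\|_*^2\,d\tau\le\frac{Cb^2K\Gamma^2}{x}\le Cb^2\Gamma^2 .
$$
The claim follows because $|w|^2/\phi=|w|^4/\|w\|^2\le\|w\|_*^2$.

\medskip
\emph{Step 4: proof of \eqref{eq:lower}.}
Let $t_0=\delta/(4b^2K)$. For $t\le\min(T,t_0)$, \eqref{eq:ode} gives $\phi(t)\le Ke^{\delta/(2K)}\le K+\delta$. Since $2b\sqrt{K+\delta}\le\delta$, we get
\begin{equation}\label{eq:short}
\phi(t)\le2K,\qquad|w(t)|\ge re^{-(K+2\delta)t}\qquad\text{for }0\le t\le\min(T,t_0).
\end{equation}
Suppose, for a contradiction, that $|w(T)|<re^{-(K+5\delta)T}$. Then $T>t_0$. By \eqref{eq:g} there is a number $\Gamma_0=Cbr$ such that $\|g(z)\|_*\le\Gamma_0$ for $\re z\le K+5\delta$. Lemma~\ref{lem:outside} gives
\begin{equation}\label{eq:horizontal}
|\hat w(z)|\le\Gamma_0\qquad\text{if }\re z\le K+5\delta\text{ and }|\im z|\ge\ell .
\end{equation}
By \eqref{eq:sizes} we can apply Lemma~\ref{lem:line} to the intervals $[K+\delta,K+2\delta]$ and $[K+4\delta,K+5\delta]$. We obtain a point $x_-$ of the first, a point $x_+$ of the second, and a constant $C_1=C_1(c_0,d)$, such that
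\begin{equation}\label{eq:vertical}
|\hat w(z)|\le\Gamma_0\exp(C_1K^{d/2})\qquad\text{if }\re z=x_\pm .
\end{equation}
Let $x_*=K+3\delta$. On the rectangle $\{x+i\tau:x_-\le x\le x_+,\ |\tau|\le\ell\}$ we compare the subharmonic function $\log(|\hat w|/\Gamma_0)$ with the harmonic function
$$
\psi(x+i\tau)=C_1K^{d/2}\;\frac{\cosh((x-x_*)/\ell)}{\cosh(\delta/\ell)}\;\frac{\cos(\tau/\ell)}{\cos1}.
$$
This function is positive on the rectangle. It is at least $C_1K^{d/2}$ on the vertical sides, because $|x_\pm-x_*|\ge\delta$. By \eqref{eq:horizontal}, \eqref{eq:vertical} and the maximum principle, $\log(|\hat w|/\Gamma_0)\le\psi$ in the rectangle. Now $\delta/\ell=(d/2)\log K$, so $\psi\le2C_1/\cos1$ at $x=x_*$. Together with \eqref{eq:horizontal}, this shows that $|\hat w|\le Cbr$ on the whole line $\re z=x_*$.

We apply \eqref{eq:plancherel} on this line and bound its left side from below by \eqref{eq:short}:
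$$
\frac{r^2}{2K}\cdot\frac{e^{2\delta t_0}-1}{2\delta}\le\int_0^{t_0}e^{2x_*t}\,\frac{|w|^2}{\phi}\,dt\le Cb^4r^2 .
$$
Here $2\delta t_0=2d^2\log^2K$, while $b^2\le K$ and $\delta\le K$. Thus $\exp(2d^2\log^2K)\le CK^4$, which is false if $C_0$ is large enough. This proves \eqref{eq:lower}.

\medskip
\emph{Step 5: proof of \eqref{eq:upper}.}
After decreasing $T$, we may assume that $\Phi=\phi(T)$ is the maximum of $\phi$ on $[0,T]$. We may also assume $\Phi\ge8K$. Put $s=1/(4b^2)$. By \eqref{eq:ode}, $\phi$ grows at most by a factor $2$ over a time $s$. Hence $T>s$, and $\Phi/2\le\phi\le\Phi$ on $[T-s,T]$. From \eqref{eq:energy} and $\sqrt K\ge16b$ we deduce
\begin{equation}\label{eq:drop}
|w(t)|^2\ge e^{7\Phi(T-t)/8}\,|w(T)|^2\qquad\text{for }T-s\le t\le T .
\end{equation}

Next apply Lemma~\ref{lem:line} to the interval $[(1+\alpha/4)K,(1+\alpha/2)K]$. With $m=bK^{(d-1)/2}$, it gives a point $x$ of this interval such that $|\hat w(z)|\le e^{Cm}\|g(z)\|_*$ for $\re z=x$. Since $x\ge K+5\delta$, Step~4 shows that $r\le e^{xT}|w(T)|$. By \eqref{eq:g}, we can use \eqref{eq:plancherel} with $\Gamma=Cb\,e^{Cm}e^{xT}|w(T)|$, and so
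$$
\int_{T-s}^Te^{-2x(T-t)}\,\frac{|w(t)|^2}{\phi(t)}\,dt\le Cb^4e^{Cm}|w(T)|^2 .
$$
We have $2x\le3K\le3\Phi/8$. By \eqref{eq:drop}, the left side is therefore at least $2\Phi^{-2}(e^{\Phi s/2}-1)|w(T)|^2$. In terms of $y=\Phi s/2=\Phi/(8b^2)$, this says that
$$
\frac{e^y-1}{y^2}\le Cb^8e^{Cm}.
$$
Since $2\le b\le m$, it follows that $y\le Cm$. Thus $\Phi\le Cb^3K^{(d-1)/2}$, as required.
\end{proof}

Proposition~\ref{prop:abstract} also applies to other equations of the form \eqref{eq:general}, in any dimension. Consider for instance a system $\partial_tu=\Delta u+F(x,u,\nabla u)$ with smooth $F$ and Dirichlet conditions on a smooth bounded domain. Let $\ub$ be a classical equilibrium, and let $u$ be a classical solution that is bounded in $C^{1,\sigma}(\overline\Omega)$ for some $\sigma>0$. Take for $-B$ the linearisation of $F$ at $\ub$, and for $h$ the Taylor remainder. By interpolation, $w=u-\ub$ satisfies $\|w\|_{C^1}\le C|w|^\alpha$ for some $\alpha\in(0,1]$. So $|h|\le C|w|^\alpha\|w\|$, and \eqref{eq:H2} holds. Hence \eqref{eq:super} forces $u\equiv\ub$ for these systems as well, with no gradient structure or spectral gap.

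\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Here $\|v\|=\|\nabla v\|_{L^2}$, and the eigenvalue bound in \eqref{eq:H1} is part of Proposition~\ref{prop:NS}. The difference $w=u-\ub$ solves $w'+Lw=h$, with $L=A+B$ as in \eqref{eq:L} and $h=-\mathbb P[(w\cdot\nabla)w]$. By \eqref{eq:R}, $\|w\|_{L^\infty}\le R$ and $|w|\le CR$. H\"older's inequality and the embedding $H^1\hookrightarrow L^6$ give
\begin{align*}
|Bv|&\le\|\ub\|_{L^\infty}\|v\|+\|\nabla\ub\|_{L^3}\|v\|_{L^6}\le CR\|v\|,\\
|h|&\le\|w\|_{L^\infty}\|w\|\le R\|w\|,\\
\|h\|_*&\le C\|w\|_{L^3}\|w\|\le CR^{1/3}|w|^{2/3}\|w\|,
\end{align*}
with $C=C(\Omega)$. So \eqref{eq:H1} and \eqref{eq:H2} hold with $\alpha=2/3$, $\beta=CR^{1/3}$, and $b$ a multiple of $R$ that depends only on $\Omega$. Proposition~\ref{prop:abstract} now gives both estimates.
\end{proof}

On the two-dimensional global attractor the dependence on $\phi(0)$ can be removed. We write $P_n$ for the projection onto the first $n$ eigenfunctions of the Stokes operator.

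\begin{corollary}\label{cor:attractor}
Let $d=2$, let $\Att$ be the global attractor of \eqref{eq:NS}, and put
$$
R=2+2\sup_{\theta\in\Att}\|\theta\|_{L^\infty}+\sup_{\theta\in\Att}\|\nabla\theta\|_{L^3}.
$$
There is a constant $C=C(\Omega)$ such that, for every $\theta\in\Att$, every steady state $\ub$ and every $n\ge CR^4\log R$,
$$
\|\nabla(\theta-\ub)\|^2_{L^2}\le CR^4(\log R)\,\|\theta-\ub\|^2_{L^2},\qquad\|\theta-\ub\|^2_{L^2}\le2\,\|P_n(\theta-\ub)\|^2_{L^2}.
$$
Moreover, no non-constant trajectory in $\Att$ converges to $\ub$ at an exponential rate larger than $CR^2\log^2R$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:attractor}]
We may assume $\theta\ne\ub$. Let $(u(t):t\in\R)$ be a trajectory in $\Att$ with $u(0)=\theta$. By forward uniqueness, $w=u-\ub$ does not vanish for $t\le0$. Since $\ub\in\Att$, condition \eqref{eq:R} holds on every time interval. Take $b$ as in the previous proof and put $K=C_0b^2\log^2b$.

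If $\phi(t)>K$ for all $t\le0$, then \eqref{eq:energy} gives $|w(t)|\to\infty$ as $t\to-\infty$. This is impossible, since $\Att$ is bounded. So $\phi(t_1)\le K$ for some $t_1\le0$, and we apply Proposition~\ref{prop:abstract} from time $t_1$. The bound \eqref{eq:upper} gives $\phi(0)\le CR^4\log R$, and \eqref{eq:lower} gives the statement on the rate. Finally, the eigenvalues of $A$ satisfy $\lambda_{n+1}\ge n/c_0$. Therefore $|(I-P_n)w(0)|^2\le c_0\phi(0)|w(0)|^2/n\le|w(0)|^2/2$ as soon as $n\ge2c_0\phi(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:eventual} we may move the origin of time so that $u$ is a strong solution, bounded in $D(A)$ on $[0,\infty)$. Put $w=u-\ub$. If $w(0)=0$, then $w(t)=0$ for all $t\ge0$ by uniqueness. When $d=2$ the new origin can be taken arbitrarily close to the old one, by Proposition~\ref{prop:NS}(iii). As $u$ is then continuous in $L^2$, we can arrange that $w(0)\neq0$ unless the original datum is $\ub$.

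Assume from now on that $w(0)\ne0$, and let constants depend on $u$. By Theorem~\ref{thm:quant}, $\phi$ is bounded on $[0,\infty)$. By \eqref{eq:ode}, $\log|w|$ is Lipschitz there. Agmon's inequality \eqref{eq:agmon} gives $\|w\|_{L^\infty}\le C|w|^{1/2}$, and so
\begin{equation}\label{eq:small}
w'+Lw=h,\qquad|h|\le C|w|^{3/2}.
\end{equation}

The rest is Perron's classical argument \cite{P29}. The operator $-L$ generates an analytic semigroup, see \cite[Chapter~1]{H81}. Call $a\in\R$ \emph{regular} if it is not the real part of an eigenvalue of $L$. For regular $a$, let $P$ be the spectral projection for the eigenvalues with real part less than $a$, and let $Q=I-P$. There is $\eta>0$ such that, for all $s\ge0$,
$$
|e^{sL}Pv|\le Ce^{(a-\eta)s}|v|,\qquad|e^{-sL}Qv|\le Ce^{-(a+\eta)s}|v| .
$$
For integers $n\ge0$, set
$$
p_n=\sup_{s\ge0}e^{-(a-\eta)s}|e^{sL}Pw(n)|,\qquad q_n=\sup_{s\ge0}e^{(a+\eta)s}|e^{-sL}Qw(n)| .
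$$
Then $p_n+q_n$ is comparable to $|w(n)|$. Since $w\to0$, \eqref{eq:small} and Duhamel's formula give $w(n+1)=e^{-L}w(n)+o(|w(n)|)$. Hence
$$
p_{n+1}\ge e^{-(a-\eta)}p_n-o(p_n+q_n),\qquad q_{n+1}\le e^{-(a+\eta)}q_n+o(p_n+q_n).
$$
If $p_n\ge q_n$ for one sufficiently large $n$, the same holds for all later $n$, and $|w(t)|\ge ce^{-(a-\eta/2)t}$ for some $c>0$. Otherwise $p_n<q_n$ for all large $n$, and $|w(t)|\le Ce^{-(a+\eta/2)t}$. So the lower and upper limits of $-t^{-1}\log|w(t)|$ lie strictly on the same side of every regular $a$. These limits are finite, and the non-regular numbers form a discrete set. Therefore the limit $\mu$ exists and is not regular.

Suppose that $\mu>0$. Then $|h(t)|\le Ce^{-5\mu t/4}$ by \eqref{eq:small}. Choose $a\in(\mu,5\mu/4)$ such that every number in $(\mu,a]$ is regular. With the corresponding projections, put $\xi=Pw(0)+\int_0^\infty e^{sL}Ph(s)\,ds$. Then
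$$
w(t)-e^{-tL}\xi=e^{-tL}Qw(0)+\int_0^te^{-(t-s)L}Qh(s)\,ds-\int_t^\infty e^{(s-t)L}Ph(s)\,ds=O(e^{-at}).
$$
Since $|w(t)|=e^{-\mu t+o(t)}$, the vector $\xi$ is non-zero and has no component for eigenvalues of real part less than $\mu$. Moving the origin of time back only applies to $\xi$ an invertible map of the finite-dimensional spectral subspace in which it lies.
\end{proof}

\section{Background material}

\subsection{Weak solutions, strong solutions, and the global attractor}\label{sec:NS}

Let $V=D(A^{1/2})$, where $A$ is the Stokes operator. By a \emph{Leray--Hopf solution} we mean a weak solution of \eqref{eq:NS} that is weakly continuous in $H$, belongs to $L^2_{\rm loc}([0,\infty);V)$, and satisfies
\begin{equation}\label{eq:LH}
|u(t)|^2+2\int_s^t\|u\|^2\le|u(s)|^2+2\int_s^t\langle f,u\rangle\qquad\text{for all }t\ge s,
\end{equation}
for $s=0$ and for almost every $s>0$. A solution is \emph{strong} on $[0,T]$ if it belongs to $L^2(0,T;D(A))\cap H^1(0,T;H)$. The following facts are standard, see \cite{CF88,T95,RRS16}.

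\begin{proposition}\label{prop:NS}
Let $d\in\{2,3\}$, and let $f\in H$ be independent of time.
\begin{enumerate}
\item[(i)] The Stokes operator has at most $c_0\lambda^{d/2}$ eigenvalues in $(0,\lambda]$, with $c_0=c_0(\Omega)$. Its domain is $V\cap H^2$, it contains every steady state, and
\begin{equation}\label{eq:agmon}
\|v\|_{L^\infty}+\|\nabla v\|_{L^3}\le C\|v\|^{1/2}|Av|^{1/2}\qquad\text{for }v\in D(A).
\end{equation}
\item[(ii)] For every $M>0$ there are $t_M,C_M>0$, depending only on $M,f,\Omega$, with the following property. Every $\theta\in V$ with $\|\theta\|\le M$ is the initial value of a unique strong solution on $[0,t_M]$, and $|Au(t)|\le C_M$ for $t_M/2\le t\le t_M$. Any weak solution with this initial value that satisfies \eqref{eq:LH} for $s=0$ coincides with it on $[0,t_M]$.
\item[(iii)] If $d=2$, Leray--Hopf solutions are unique and continuous in $H$. For each $t_0>0$ they are strong and bounded in $D(A)$ on $[t_0,\infty)$. The global attractor $\Att$ is the union of all bounded trajectories defined for $t\in\R$, and it is bounded in $D(A)$.
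\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:eventual}
If a Leray--Hopf solution converges in $H$ as $t\to\infty$, then from some time on it is strong and bounded in $D(A)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:eventual}]
Put $M^2=\|f\|_*^2+1$. By \eqref{eq:LH} and Young's inequality, for almost every $s$ and all $t\ge s$,
$$
\int_s^t\|u\|^2\le|u(s)|^2-|u(t)|^2+(t-s)\|f\|_*^2 .
$$
The difference $|u(s)|^2-|u(t)|^2$ tends to zero as $s\to\infty$. So for every large $t$, the interval $(t-t_M,t-t_M/2)$ contains a set of positive measure on which $\|u\|\le M$. Choose a time $s$ in this set from which \eqref{eq:LH} holds. By Proposition~\ref{prop:NS}(ii), $u$ is strong on $[s,s+t_M]$, which is a neighbourhood of $t$, and $|Au(t)|\le C_M$.
\end{proof}

\subsection{Resolvent bounds}\label{sec:resolvent}

We return to the abstract setting \eqref{eq:H1}. Fix $K\ge4b^2$ and put $\ell=4b\sqrt K$. We write $\Res(z)=(L-z)^{-1}$, and $|\cdot|_{\rm op}$ for the operator norm on $H$. Constants depend only on $c_0$ and $d$.

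\begin{lemma}\label{lem:outside}
If $\re z\le2K$ and $|\im z|\ge\ell$, then $L-z$ is invertible, $|\Res(z)|_{\rm op}\le2/\ell$, and
$$
|\Res(z)g|\le\|g\|_*\qquad\text{for all }g\in H .
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:outside}]
Let $\lambda$ be an eigenvalue of $A$. We use $|\lambda-z|\ge\ell$ if $\lambda\le4K$, and $|\lambda-z|\ge\lambda/2$ if $\lambda>4K$. In both cases
\begin{equation}\label{eq:multipliers}
\frac{\sqrt\lambda}{|\lambda-z|}\le\frac1{2b},\qquad\frac{\lambda}{|\lambda-z|}\le\frac{\sqrt K}{b}.
\end{equation}
The first bound gives $|B(A-z)^{-1}|_{\rm op}\le1/2$. So $L-z=(I+B(A-z)^{-1})(A-z)$ is invertible, and $|\Res(z)|_{\rm op}\le2/\ell$. The identity $\Res(z)=(A-z)^{-1}-\Res(z)B(A-z)^{-1}$ and \eqref{eq:multipliers} now give
$$
|\Res(z)g|\le\Big(\frac1{2b}+\frac{2\sqrt K}{\ell}\Big)\|g\|_*=\frac{\|g\|_*}{b}.\qedhere
$$
\end{proof}

Inside the strip $|\im z|<\ell$ we need only a crude bound on suitable vertical segments. We use the minimum modulus theorem in the following form, which is \cite[Chapter~I, Theorem~11]{L64} with the parameter $\eta$ there equal to $1/24$.

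\begin{lemma}\label{lem:cartan}
Let $D$ be holomorphic near the disc $|z-z_0|\le2er$, with $D(z_0)=1$ and $|D|\le N$ on this disc. Then $\log|D|\ge-7\log N$ on the disc $|z-z_0|\le r$, outside a family of discs whose radii sum to at most $r/6$.
\end{lemma}

The next proof opens a gap in the spectrum of $A$ by a perturbation of finite rank, and then estimates a determinant. This is the method of the artificial lacuna of Markus and Matsaev, see \cite{M88}. We give the details because we need the dependence on $b$ and $K$.

\begin{lemma}\label{lem:line}
Every interval $J\subset[K,2K]$ of length $|J|\ge80\ell$ contains a point $x$ such that $L-z$ is invertible on the line $\re z=x$, and on this line
$$
|\Res(z)g|\le C\exp\Big(\frac{CK^{d/2}\ell}{|J|}\Big)\|g\|_*\qquad\text{for all }g\in H .
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
Put $\rho=40\ell$. The interval $J$ contains at least $|J|/(4\rho)$ disjoint open intervals of length $2\rho$. By \eqref{eq:H1}, one of them, say $(x_0-\rho,x_0+\rho)$, contains a number $n\le CK^{d/2}\ell/|J|$ of eigenvalues of $A$. Let $\Pi$ be the corresponding spectral projection, of rank $n$.

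The operator $A_1=A+2\rho\Pi$ has no eigenvalue in $(x_0-\rho,x_0+\rho)$. Let $|\re z-x_0|\le\rho/2$. Every eigenvalue of $A_1$ is at distance at least $\rho/2\ge\ell$ from $z$, and the eigenvalues of $A$ larger than $4K$ have not been moved. As in \eqref{eq:multipliers}, it follows that $|B(A_1-z)^{-1}|_{\rm op}\le1/2$. So
$$
\Res_1(z)=(L+2\rho\Pi-z)^{-1}
$$
is holomorphic in this strip, with $|\Res_1(z)|_{\rm op}\le4/\rho$. Define an operator on the range of $\Pi$ by
$$
M(z)=I-2\rho\,\Pi\Res_1(z)\Pi,\qquad\text{so that}\qquad|M(z)|_{\rm op}\le9 .
$$
The equation $(L-z)v=g$ is equivalent to $v=\Res_1(z)g+2\rho\Res_1(z)\Pi v$. Applying $\Pi$ reduces it to $M(z)\Pi v=\Pi\Res_1(z)g$. Hence $L-z$ is invertible whenever $M(z)$ is, and then
\begin{equation}\label{eq:schur}
|\Res(z)|_{\rm op}\le\frac4\rho\big(1+8|M(z)^{-1}|_{\rm op}\big).
\end{equation}

Suppose that $n\ge1$. At $z_0=x_0+i\ell$, Lemma~\ref{lem:outside} applies, and the resolvent identity gives $M(z_0)^{-1}=I+2\rho\,\Pi\Res(z_0)\Pi$. This operator has norm at most $161$, so $|\det M(z_0)|\ge161^{-n}$. Apply Lemma~\ref{lem:cartan} to $D=\det M/\det M(z_0)$, with $r=3\ell$ and $N=(9\cdot161)^n$. This is allowed because $2er<\rho/2$.

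The projections of the exceptional discs on the real axis have total length at most $\ell$. So there is $x\in[x_0-\ell,x_0+\ell]$ for which the segment $\Sigma=\{x+i\tau:|\tau|\le\ell\}$ avoids them all. As $\Sigma$ lies in the disc $|z-z_0|\le3\ell$, we have $|\det M|\ge e^{-Cn}$ on $\Sigma$. The modulus of the determinant is the product of the singular values, so
$$
|M(z)^{-1}|_{\rm op}\le\frac{9^{\,n-1}}{|\det M(z)|}\le e^{Cn}\qquad\text{for }z\in\Sigma .
$$
By \eqref{eq:schur}, $|\Res(z)|_{\rm op}\le Ce^{Cn}/\ell$ on $\Sigma$. If $n=0$, the same bound holds with $x=x_0$, since then $\Res=\Res_1$.

Finally, let $z_1=x+i\ell$. For $z\in\Sigma$ we have $\Res(z)=\big(I+(z-z_1)\Res(z)\big)\Res(z_1)$ and $|z-z_1|\le2\ell$. Lemma~\ref{lem:outside} at $z_1$ then gives $|\Res(z)g|\le Ce^{Cn}\|g\|_*$. On the rest of the line $\re z=x$, Lemma~\ref{lem:outside} applies directly.
\end{proof}

\begin{thebibliography}{99}

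\bibitem{AN63} S.~Agmon and L.~Nirenberg, Properties of solutions of ordinary differential equations in Banach space, \emph{Comm. Pure Appl. Math.} 16 (1963), 121--239.

\bibitem{AN67} S.~Agmon and L.~Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967), 207--229.

\bibitem{BT73} C.~Bardos and L.~Tartar, Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, \emph{Arch. Rational Mech. Anal.} 50 (1973), 10--25.

\bibitem{CF88} P.~Constantin and C.~Foias, \emph{Navier--Stokes Equations}, University of Chicago Press, 1988.

\bibitem{EKZ13} A.~Eden, V.~Kalantarov and S.~Zelik, Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors, \emph{Russian Math. Surveys} 68 (2013), 199--226.

\bibitem{FS84} C.~Foias and J.-C.~Saut, Asymptotic behavior, as $t\to+\infty$, of solutions of Navier--Stokes equations and nonlinear spectral manifolds, \emph{Indiana Univ. Math. J.} 33 (1984), 459--477.

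\bibitem{G86} J.-M.~Ghidaglia, Long time behaviour of solutions of abstract inequalities: applications to thermo-hydraulic and magnetohydrodynamic equations, \emph{J. Differential Equations} 61 (1986), 268--294.

\bibitem{H81} D.~Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{IKX26} B.~Ingimarson, I.~Kukavica and Q.~Xu, Inertial manifolds for higher-order equations on the circle and the Navier--Stokes equations on the sphere, arXiv:2612.41580.

\bibitem{K71} M.~V.~Keldysh, On the completeness of the eigenfunctions of some classes of non-selfadjoint linear operators, \emph{Russian Math. Surveys} 26:4 (1971), 15--44.

\bibitem{KN26} D.~Konen and R.~Nickl, On statistical inference for non-linear dynamical systems evolving in their global attractor, arXiv preprint, 2026.

\bibitem{KZ18} A.~Kostianko and S.~Zelik, Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions, \emph{Commun. Pure Appl. Anal.} 17 (2018), 285--317.

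\bibitem{K07} I.~Kukavica, Log-log convexity and backward uniqueness, \emph{Proc. Amer. Math. Soc.} 135 (2007), 2415--2421.

\bibitem{L64} B.~Ya.~Levin, \emph{Distribution of Zeros of Entire Functions}, Transl. Math. Monogr. 5, Amer. Math. Soc., 1964.

\bibitem{M88} A.~S.~Markus, \emph{Introduction to the Spectral Theory of Polynomial Operator Pencils}, Transl. Math. Monogr. 71, Amer. Math. Soc., 1988.

\bibitem{P29} O.~Perron, \"Uber Stabilit\"at und asymptotisches Verhalten der Integrale von Differentialgleichungssystemen, \emph{Math. Z.} 29 (1929), 129--160.

\bibitem{RRS16} J.~C.~Robinson, J.~L.~Rodrigo and W.~Sadowski, \emph{The Three-Dimensional Navier--Stokes Equations}, Cambridge University Press, 2016.

\bibitem{T95} R.~Temam, \emph{Navier--Stokes Equations and Nonlinear Functional Analysis}, 2nd ed., SIAM, 1995.

\bibitem{Y89} V.~I.~Yudovich, \emph{The Linearization Method in Hydrodynamical Stability Theory}, Transl. Math. Monogr. 74, Amer. Math. Soc., 1989.

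\bibitem{Z14} S.~Zelik, Inertial manifolds and finite-dimensional reduction for dissipative PDEs, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144 (2014), 1245--1327.

\end{thebibliography}

\end{document}
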